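\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\DeclareMathOperator{\ord}{ord}
\newcommand{\E}{\mathbb E}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{A sharp prime number theorem for monotone Boolean functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every monotone set of odd $n$-digit binary integers of density $\alpha\ge 2^{-cn}$ contains the expected number of primes, up to a relative error $O(\sqrt{\log(e/\alpha)/n})$. This error is best possible throughout the range. The proof is unconditional.
\end{abstract}
\maketitle

\section{Introduction}

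Let $N=2^n$ and $m=n-1$. Writing $x=1+\sum_{j=1}^m x_j2^j$, we regard the set $\Omega$ of odd integers in $[1,N)$ as the cube $\{0,1\}^m$, with uniform average $\E$. Let $\Lambda$ be the von Mangoldt function. Throughout, $n$ is large.

\begin{theorem}\label{T1}
There is an absolute constant $c>0$ such that every monotone $f:\Omega\to\{0,1\}$ with $\alpha=\E[f]\ge 2^{-cn}$ satisfies
\be\label{main}
\sum_{x\in\Omega}\Lambda(x)f(x)=\alpha N\Big(1+O\Big(\sqrt{\frac{\log(e/\alpha)}{n}}\Big)\Big),
\ee
with an absolute implied constant. The same holds if $f$ is increasing in some digits and decreasing in the others.
\end{theorem}

\begin{theorem}\label{T2}
For every $2^{-cn}\le\alpha\le\frac12$ there is a monotone $f:\Omega\to\{0,1\}$ with $\alpha\le\E[f]\lesssim\alpha$ and
$$
\Big|\sum_{x\in\Omega}\Lambda(x)f(x)-N\,\E[f]\Big|\gtrsim\alpha N\sqrt{\frac{\log(e/\alpha)}{n}}.
$$
\end{theorem}

Thus the formula $\sum\Lambda f\sim N\,\E[f]$ holds uniformly over monotone $f$ with $\E[f]\ge\alpha(n)$ if and only if $\alpha(n)=2^{-o(n)}$. For densities bounded below, the optimal error is $N/\sqrt n$. We also obtain a Sperner theorem for the primes.

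\begin{corollary}
The largest antichain in $\Omega$ consisting of primes has size $\asymp Nn^{-3/2}$.
\end{corollary}

The problem goes back to G.~Kalai. In \cite{B1}, Bourgain proved a lower bound of the expected order for $\sum\Lambda f$ when $\E[f]$ is bounded below, with an error term $O(n^{-1/28}\log n)$, and expressed doubt that an asymptotic formula holds for general monotone $f$. He had obtained such a formula for the majority function \cite{B2} (see also \cite{D-M-R}), and had shown that the M\"obius function is orthogonal to monotone functions \cite{B3}. He later counted primes with $cn$ prescribed digits \cite{B4}. For those particular sets his result is more precise than \eqref{main}. We have not tried to make $c$ large.

The arguments of \cite{B1,B3} rest on the $L^2$ tail bound of Bshouty and Tamon \cite{B-T}. For \eqref{main} we need an approximation in $L^1$, with an error proportional to $\alpha$ and without the logarithm that is lost by using the noise operator (cf.\ \cite{F-K-V}). Put
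$$
L=\log(e/\alpha),\qquad \kappa=\sqrt{L/m}\ge m^{-1/2}.
$$

\begin{proposition}\label{P1}
Let $f$ be a monotone Boolean function on $\{0,1\}^m$ of mean $\alpha>0$, and let $0<\delta\le1$. There is a real polynomial $\Phi$ of degree at most $\delta m$ with
$$
\|\Phi\|_2^2\le\alpha,\qquad \|f-\Phi^2\|_1\lesssim\delta^{-2}\kappa\alpha .
$$
\end{proposition}

In \S2 we show that polynomials of degree $\delta n$ cannot distinguish $\Lambda$ from a certain bounded function $\Lambda^\sharp$. The method is that of \cite{B4}. Proposition \ref{P1} is proved in \S3, together with the analogue of \eqref{main} for $\Lambda^\sharp$.

Since $\Lambda$ is unbounded, $f$ cannot yet be replaced by $\Phi^2$. As in \cite{B1}, we use monotonicity to move the mass of each prime to neighbouring points of the cube. We move it a large fixed number of steps, either all up or all down. In \S4 we show that the smoothed function is bounded, apart from a part which has little mass on any large monotone set. That adding powers of two smooths the primes is an idea of Romanoff \cite{Ro}, developed by Linnik and by Gallagher \cite{Ga2}. The pieces are assembled in \S5.

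\section{On the low Walsh levels of the von Mangoldt function}

Put $\sigma_j=\pm(2x_j-1)$, with an arbitrary fixed sign for each $j$. From now on, \emph{monotone} means increasing in every $\sigma_j$, which covers both assertions of Theorem \ref{T1}. The Walsh functions are $w_S=\prod_{j\in S}\sigma_j$, and a polynomial of degree $\le d$ is a combination of the $w_S$ with $|S|\le d$. Norms on $\Omega$ are normalized. We write $e(y)=e^{2\pi iy}$ and $e_\theta(x)=e(\theta x)$, and $\omega(r)$ is the number of prime factors of $r$.

Let $\mathcal F(Q)$ be the set of reduced fractions $\theta=a/r\pmod 1$ with $r\le Q$ odd. Put
$$
J=\{j:\ n/4\le j<3n/4\},\qquad \mathcal E(\theta)=\frac1n\sum_{j\in J}\sin^2(\pi2^j\theta).
$$
Fix $\ve=1/2000$. We call $\theta$ \emph{resonant} if $\mathcal E(\theta)\le\eta$, where $\eta$ is given by the next lemma.

\begin{lemma}\label{L1}
There is an absolute $\eta>0$ such that the following hold for $1\le Q\le N^{1/100}$.
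\begin{itemize}
\item[(i)] $\mathcal F(Q)$ contains $O(Q^\ve)$ resonant fractions.
\item[(ii)] $\mathcal E(\theta)\gtrsim1/\log r$ for $0\ne\theta=a/r\in\mathcal F(Q)$.
\item[(iii)] If $\theta$ is not resonant, $|A|\le1$ does not depend on the digits in $J$, and $\deg P\le\eta n/4$, then $|\E[Ae_\theta P]|\le e^{-\eta n/8}\|P\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\ell$ be minimal with $2^\ell>Q^2$, and choose at least $n/4\ell$ disjoint intervals of length $\ell$ in $J$. For resonant $\theta$, the sum of $\sin^2(\pi2^j\theta)$ is at most $8\eta\ell$ on at least half of these intervals. So one interval $[j_0,j_0+\ell)$ has this property for at least half of the resonant $\theta$.

The points $2^{j_0}\theta \pmod 1$ are $Q^{-2}$-separated, hence determined by their first $\ell$ binary digits. If the digits in places $i+1$ and $i+2$ differ, then $\sin^2(\pi2^{j_0+i}\theta)\ge\frac12$. The number of resonant $\theta$ is therefore at most $4\sum_{i\le16\eta\ell}\binom\ell i$, which is $O(2^{\ve\ell/2})$ if $\eta$ is small.

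(ii) We have $\|2^j\theta\|\ge1/r$ for all $j$, and this distance to $\mathbb Z$ doubles as long as it is below $\frac14$. So any $\lceil\log_2r\rceil$ consecutive indices include one with $\|2^j\theta\|\ge\frac14$.

(iii) Fix the digits outside $J$. The squared moduli of the Walsh coefficients of $e_\theta$ give the law of a random set $S\subset J$ which contains each $j$ independently with probability $\sin^2(\pi2^j\theta)$. The mass on $|S|\le\eta n/4$ is at most
$$
2^{\eta n/4}\prod_{j\in J}\big(1-\tfrac12\sin^2(\pi2^j\theta)\big)\le e^{-\eta n/4}.
$$
Now apply Cauchy--Schwarz.
\end{proof}

We need two facts about the nontrivial zeros $\rho$ of Dirichlet $L$-functions. The first is the log-free density estimate \cite[Theorem 6]{Ga1}: for an absolute $C_0$, $T\ge2$ and $0\le u\le1$,
\be\label{dens}
\sum_{q\le T}\ \sum_{\chi\ (q)\text{ primitive}}\#\{\rho:\ L(\rho,\chi)=0,\ \operatorname{Re}\rho\ge1-u,\ |\operatorname{Im}\rho|\le T\}\lesssim T^{C_0u}.
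\ee
The second is the zero-free region of Iwaniec \cite{Iw}: if the modulus $q$ is a power of $2$, $T\ge 3$ and $|\operatorname{Im}\rho|\le T$, then
\be\label{zf}
1-\operatorname{Re}\rho\gtrsim(\log qT\,\log\log qT)^{-3/4}.
\ee
(No exceptional zero arises, since only finitely many real primitive characters have such a conductor.)

Set
$$
\gamma=\min\Big(\frac1{40C_0},\frac1{400},\frac\eta{48}\Big),\qquad B=2^{\lfloor\gamma n\rfloor},
$$
so that $B^4\le N^{1/100}$ and $B^6\le e^{\eta n/8}$.

\begin{lemma}\label{L2}
There is an absolute $0<\delta\le\eta/4$ such that every $P$ of degree $\le\delta n$ satisfies
$$
\|P\|_2\le B^{1/10}\|P\|_1,\qquad \int_0^1\Big|\sum_{x\in\Omega}P(x)e(\xi x)\Big|\,d\xi\lesssim B^{1/5}\|P\|_1 .
$$
\end{lemma}

\begin{proof}
This is a variant of \cite[Lemmas 1, 2]{B4}. For small $\delta$ there are at most $B^{1/10}$ sets $S$ with $|S|\le\delta n$, and each Walsh coefficient of $P$ is at most $\|P\|_1$ in modulus. So it suffices to bound the integral by $O(B^{1/10})$ when $P=w_S$.

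In this case the integrand is at most $2^{|S|}\prod_{j\notin S}|1+e(2^j\xi)|$. The complement of $S$ consists of at most $|S|+1$ intervals, of lengths $\ell_i$ say. For $1$-periodic $\Psi\ge0$, averaging over the shifts of $\xi$ by multiples of $2^{-\ell}$ gives
$$
\int_0^1\Big|\sum_{0\le y<2^\ell}e(y\xi)\Big|\Psi(2^\ell\xi)\,d\xi\lesssim(\ell+1)\int_0^1\Psi .
$$
Apply this to the intervals in increasing order. The integral is at most $C^{|S|+1}\prod(\ell_i+1)\le C_\gamma^{|S|+1}2^{\gamma n/20}$, which suffices for small $\delta$.
\end{proof}

This $\delta$ is fixed in the rest of the paper, except in the proof of Proposition \ref{P1}.

\begin{proposition}\label{P2}
There are functions $A_\theta$ on $\Omega$, for $\theta=a/r\in\mathcal F(B)$, which do not depend on the digits in $J$ and satisfy
\be\label{Abd}
|A_\theta|\lesssim r^{-1/3},\qquad A_0=2+O(1/n),
\ee
with the following property. If $\Lambda^\sharp=\sum_{\theta\in\mathcal F(B)\text{ resonant}}A_\theta e_\theta$, then $\|\Lambda^\sharp\|_\infty\lesssim1$ and
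\be\label{low}
|\E[(\Lambda-\Lambda^\sharp)P]|\lesssim n^{-1}\|P\|_1\qquad\text{whenever }\deg P\le\delta n .
\ee
\end{proposition}

\begin{proof}
Let $M=N/B^3$. For $x\in\Omega$ put
$$
a_\theta(x)=\frac1M\sum_{0\le l<M}\Lambda(x+Bl)\,e\big(-\theta(x+Bl)\big),\qquad A_\theta(x)=a_\theta(x^*),
$$
where $x^*$ is $x$ with the digits in $J$ replaced by $0$. Since $x-x^*$ is a multiple of $B$ and is less than $2N^{3/4}$,
\be\label{star}
|a_\theta(x)-A_\theta(x)|\lesssim nB^2N^{-1/4}.
\ee

\emph{The coefficients.} Let $q=Br$ and $T=B^{10}$. For $(y,q)=1$, expand
$$
1_{[y\equiv x\ (B)]}\,e(-\theta y)=\sum_{\chi\ (q)}c(\chi)\chi(y).
$$
The standard evaluation of Gauss sums gives $c(\chi_0)=\mu(r)/\phi(q)$ and $|c(\chi)|\le\sqrt r/\phi(q)$. In $a_\theta(x)$ we may discard the integers $y=x+Bl$ with $(y,q)>1$ or $y<N^{1/2}$, at a cost $O(1/B)$. For $N^{1/2}\le y_1\le y_2\le2N$ the explicit formula \cite[Proposition 5.25]{I-K} gives
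$$
\sum_{y_1\le y<y_2}\Lambda(y)\chi(y)=1_{[\chi=\chi_0]}(y_2-y_1)-\sum_{|\operatorname{Im}\rho|\le T}\int_{y_1}^{y_2}y^{\rho-1}dy+O\Big(\frac{Nn^2}T\Big).
$$
Here $\rho$ runs over the nontrivial zeros for the primitive character inducing $\chi$. Our interval has length $BM$, and $B/\phi(q)=2/\phi(r)$. Hence
$$
a_\theta(x)=\frac{2\mu(r)}{\phi(r)}+O\Big(\frac{\sqrt r}{\phi(r)}Z_q+\frac1B\Big),\qquad Z_q=\sum_{\chi\ (q)}\ \sum_{|\operatorname{Im}\rho|\le T}N^{-(1-\operatorname{Re}\rho)/2}.
$$
We have $T^{C_0}\le N^{1/4}$. By \eqref{dens} and partial summation, $Z_q\lesssim N^{-u/4}$ if all the zeros involved satisfy $1-\operatorname{Re}\rho\ge u\ge0$. Thus $Z_q\lesssim1$ always, and $Z_B\lesssim1/n$ by \eqref{zf}. This proves \eqref{Abd}. Lemma \ref{L1}(i) now gives $\|\Lambda^\sharp\|_\infty\lesssim1$.

\emph{The circle method.} Let $\mathcal S(\xi)=\sum_{y\le2N}\Lambda(y)e(-\xi y)$ and $\mathcal D(\beta)=M^{-1}\sum_{0\le l<M}e(l\beta)$. For $x\in\Omega$,
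\be\label{mult}
\Lambda(x)-\sum_{\theta\in\mathcal F(B)}a_\theta(x)e_\theta(x)=\int_0^1\mathcal S(\xi)\big(1-\mathfrak m(\xi)\big)e(\xi x)\,d\xi,
\ee
where $\mathfrak m(\xi)=\sum_{\theta\in\mathcal F(B)}\mathcal D(B(\xi-\theta))$. The points $B\theta$ are $B^{-2}$-separated modulo $1$. So at most one $\theta$ has $\|B(\xi-\theta)\|<\frac12B^{-2}$, and the others contribute $O(B^4/M)=O(1/B)$ to $\mathfrak m(\xi)$. In particular $|\mathfrak m|\lesssim1$.

Given $\xi$, choose a reduced fraction $a/q$ with $q\le N/B$ and $|\xi-a/q|\le B/qN$. If $q>B$, Vinogradov's estimate \cite[Theorem 13.6]{I-K} gives
$$
|\mathcal S(\xi)|\lesssim n^4\big(Nq^{-1/2}+N^{4/5}+(Nq)^{1/2}\big)\lesssim n^4NB^{-1/2}.
$$
If $q\le B$, then $a/q\equiv\theta+a'/B\pmod1$ for some $\theta\in\mathcal F(B)$ and $a'\in\mathbb Z$. Hence $\|B(\xi-\theta)\|\le B^2/N$ and $\mathfrak m(\xi)=1+O(1/B)$. In both cases $|\mathcal S(1-\mathfrak m)|\lesssim n^4NB^{-1/2}$.

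By Lemma \ref{L2}, the correlation of \eqref{mult} with $P$ is $O(n^4B^{-3/10}\|P\|_1)$. Replacing $a_\theta$ by $A_\theta$ costs $O(nB^4N^{-1/4}\|P\|_1)$, by \eqref{star}. Deleting the non-resonant $\theta$ costs $O(B^2e^{-\eta n/8}\|P\|_2)=O(B^{-3}\|P\|_1)$, by Lemma \ref{L1}(iii). This proves \eqref{low}.
\end{proof}

\section{Monotone functions and proof of Proposition \ref{P1}}

Let $f$ be monotone and Boolean, of mean $\alpha>0$. Put $Y=\sum_j\sigma_j$, and let $\tau_j$ denote the flip of the $j$-th digit, acting on points and on functions. Write $\E_t$ for the average with density $\prod_j(1+t\sigma_j)$.

For $0\le t\le1$, let $R_t^\pm g(x)$ be the expected value of $g$ after each $\sigma_j(x)$ is reset to $\pm1$, independently with probability $t$. Then $\E[R_t^\pm g]=\E_{\pm t}[g]$. We first record some standard estimates.

\begin{lemma}\label{L3}
For real $|a_j|\le1$ and $0<t\le1$,
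\begin{gather}
\E\Big[f\,\Big|\sum_ja_j\sigma_j\Big|\Big]\le2m\kappa\alpha,\qquad \sum_j\|f-\tau_jf\|_1\le4m\kappa\alpha,\label{inf}\\
\E_t[f]\le\alpha\exp(2tm\kappa+t^2m),\qquad \alpha-\E_{-t}[f]\le3tm\kappa\alpha.\label{bias}
\end{gather}
\end{lemma}

\begin{proof}
We have $\E[\exp(\kappa|\sum a_j\sigma_j|)]\le2e^{m\kappa^2/2}$. Jensen's inequality on $[f=1]$ then gives the first bound. The second follows because $\|f-\tau_jf\|_1=2\E[f\sigma_j]$.

By H\"older's inequality, $\E_t[f]\le\E[fe^{tY}]\le\alpha^{1-1/p}e^{pt^2m/2}$. Taking $p=1+\kappa/t$ gives the third bound. The last is trivial if $t^2m>1$. Otherwise use $\prod(1-t\sigma_j)\ge e^{-tY-t^2m}$ and Jensen's inequality to get $\E_{-t}[f]\ge\alpha\exp(-2tm\kappa-t^2m)\ge\alpha e^{-3tm\kappa}$.
\end{proof}

Let $\Delta=\frac1{2m}\sum_j(1-\tau_j)$, so that $\Delta w_S=\frac{|S|}mw_S$. The main point of this section is a weighted estimate for the unitary group $e^{is\Delta}$.

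\begin{lemma}\label{L4}
Let $F>0$ be decreasing, $g:\Omega\to\mathbb C$, $s\in\mathbb R$ and $0<t\le1$. Then
$$
\E\Big[\frac{|e^{is\Delta}g|^2}{R_t^-F}\Big]\le\exp\Big(\frac{s^2}{4mt}\Big)\,\E\Big[\frac{|g|^2}F\Big].
$$
\end{lemma}

\begin{proof}
Up to a scalar of modulus one, $e^{is\Delta}$ is the product of the operators $W_j=\cos u-i\tau_j\sin u$, where $u=s/2m$. Likewise $R_t^-$ is a product of operators acting on one digit each, and these preserve positive decreasing functions. So it suffices to prove the inequality for one digit, with constant $1+u^2/t$.

Let $a=F(+1)\le b=F(-1)$, and put $D=\operatorname{diag}(a,b)$ and $D'=\operatorname{diag}(a+t(b-a),b)$. Since $W=W_j$ is unitary,
$$
WDW^*=aI+(b-a)vv^*,\qquad v=(-i\sin u,\cos u)^{\mathsf T}.
$$
By Cauchy--Schwarz, $vv^*\le(1+u^2/t)\operatorname{diag}(t,1)$. Therefore $WDW^*\le(1+u^2/t)D'$. This says that $\|D'^{-1/2}WD^{1/2}\|^2\le1+u^2/t$, as required.
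\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By \eqref{inf}, $\|\Delta f\|_1\le2\kappa\alpha$. We claim that
\be\label{wave}
\E\big[f\,|e^{is\Delta}\Delta f|\big]\lesssim(1+|s|)\kappa\alpha\qquad(s\in\mathbb R).
\ee
If $1+s^2>m$, the left side is at most $\|f\|_2\|\Delta f\|_2\le\alpha$, which suffices.

Otherwise put $t=(1+s^2)/m$ and $F=R^-_{1/m}(1-f)+\beta$, with $\beta>0$. Then $|\Delta f|\le F$. This is clear where $f=0$, since $F\ge1$ there. If $f(x)=1$ and exactly $l$ neighbours of $x$ have $f=0$, then monotonicity gives
$$
F(x)\ge1-(1-1/m)^l\ge l/2m=\Delta f(x).
$$
Hence $\E[|\Delta f|^2/F]\le2\kappa\alpha$.

Next, $R_t^-F=R^-_{t'}(1-f)+\beta$ for some $t'\le t+1/m$. Since $R^-_{t'}(1-f)=1$ where $f=0$, \eqref{bias} gives
$$
\E[fR_t^-F]=\alpha-\E_{-t'}[f]+\beta\alpha\lesssim(1+s^2)\kappa\alpha+\beta .
$$
Apply Cauchy--Schwarz with the weight $R_t^-F$, use Lemma \ref{L4}, and let $\beta\to0$. This proves \eqref{wave}. Integrating in $s$, we obtain
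\be\label{wave2}
\E\big[f\,|f-e^{is\Delta}f|\big]\lesssim(|s|+s^2)\kappa\alpha .
\ee

Fix a smooth function $0\le\vartheta\le1$, supported in $[-1,1]$, with $\vartheta(0)=1$. Write $\vartheta(y)=\int\hat\vartheta(s)e^{isy}ds$. Put $\Phi=\vartheta(\Delta/\delta)f$ and $g=f-\Phi$. Then $\deg\Phi\le\delta m$ and $\|\Phi\|_2^2\le\alpha$. From $g=\int\hat\vartheta(s)(f-e^{is\Delta/\delta}f)\,ds$ and \eqref{wave2},
$$
\E[f|g|]\lesssim\delta^{-2}\kappa\alpha .
$$
Also $(1-\vartheta(y))^2\lesssim y$ for $y\ge0$, so $\|g\|_2^2\lesssim\delta^{-1}\E[f\Delta f]\lesssim\delta^{-1}\kappa\alpha$. Finally $f^2=f$, so that $f-\Phi^2=2fg-g^2$.
\end{proof}

\begin{lemma}\label{L5}
$\E[\Lambda^\sharp f]=2\alpha+O(\kappa\alpha)$.
\end{lemma}

\begin{proof}
Let $0\ne\theta=a/r\in\mathcal F(B)$. Since $\tau_jx=x+(1-2x_j)2^j$,
$$
\sum_{j\in J}(e_\theta-\tau_je_\theta)=\big(2n\mathcal E(\theta)-i\lambda\big)e_\theta,\qquad \lambda(x)=\sum_{j\in J}(1-2x_j)\sin(2\pi2^j\theta).
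$$
Multiply by $A_\theta f$ and average. As $\tau_jA_\theta=A_\theta$ for $j\in J$, we get
$$
2n\mathcal E(\theta)\,|\E[A_\theta e_\theta f]|\le\|A_\theta\|_\infty\Big(\sum_j\|f-\tau_jf\|_1+\E[f|\lambda|]\Big).
$$
By \eqref{inf}, \eqref{Abd} and Lemma \ref{L1}(ii), $|\E[A_\theta e_\theta f]|\lesssim\kappa\alpha\,r^{-1/3}\log r$. The sum of this over resonant $\theta$ is $O(\kappa\alpha)$, by Lemma \ref{L1}(i). The term $\theta=0$ is $2\alpha+O(\alpha/n)$.
\end{proof}

\section{The smoothed function $V$}

Let $X$ be a sum of $k$ independent random variables, each uniform on $\{\pm2^j:1\le j\le m\}$. We write $\mathbf E$ and $\mathbf P$ for expectation and probability with respect to such variables. Define
$$
V(x)=\mathbf E\,(\Lambda1_\Omega)(x+X)\qquad(x\in\Omega),
$$
and note that $0\le V\le n$.

\begin{proposition}\label{P3}
There are absolute constants $k$ and $C_1$ such that $H=\max(V-C_1,0)$ satisfies
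$$
\E[HP]\lesssim n^{-2/3}\,\E[P]
$$
for every nonnegative $P$ of degree $\le\delta n$.
\end{proposition}

We use the following theorem of Bourgain \cite{B5}. For every $\beta>0$ there is $\ve_0>0$ such that, for every modulus $r$ and every subgroup $\mathcal H$ of $(\mathbb Z/r\mathbb Z)^*$ with $|\mathcal H|\ge r^\beta$,
\be\label{sub}
\max_{(a,r)=1}\Big|\sum_{y\in\mathcal H}e(ay/r)\Big|\lesssim_\beta r^{-\ve_0}|\mathcal H| .
\ee
Let $\ord(r)$ be the order of $2$ modulo the odd integer $r$. In order to apply \eqref{sub}, we shall sieve only with moduli of large order. The next lemma, of a familiar type (cf.\ \cite{K-R}), shows that this loses only a constant factor.

\begin{lemma}\label{L6}
The sum of $1/\phi(u)$ over odd squarefree $u$ with $\ord(u)<u^{1/10}$ converges.
\end{lemma}

\begin{proof}
It suffices to show that $O(U(\log U)^{-3})$ such $u$ lie in $(U,2U]$. Call an odd prime $p$ bad if $\ord(p)<p^{1/3}$. A bad prime $p\le y$ divides $\prod_{i\le y^{1/3}}(2^i-1)$, so there are at most $y^{2/3}$ of them. Hence $\sum_{p\text{ bad}}p^{-3/4}<\infty$.

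Let $u_1$ be the product of the bad primes dividing $u$, and put $z=(\log U)^{1/4}$. We discard three classes of $u$.
\begin{itemize}
\item Those with $u_1>U^{1/2}$. There are $\lesssim U^{7/8}\prod_{p\text{ bad}}(1+p^{-3/4})\lesssim U^{7/8}$ of these.
\item Those with $\omega(u)>z$. There are $\lesssim2^{-z}U\log U$ of these.
\item Those with distinct prime factors $p,p'$ such that $(p-1,p'-1)>e^z$. Their number is at most $2U\sum_{g>e^z}(\sum_{i\le2U}1/gi)^2\lesssim e^{-z}U(\log U)^2$.
\end{itemize}
For the remaining $u$, use $\operatorname{lcm}(a_1,\dots,a_l)\ge\prod a_i/\prod_{i<j}(a_i,a_j)$ and $\ord(p)\mid p-1$. This gives
$$
\ord(u)\ge(u/u_1)^{1/3}e^{-z^3}\ge U^{1/6}e^{-z^3}>u^{1/10}
$$
for large $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
\emph{A sieve majorant.} Choose $u_0$ so that the terms $u>u_0$ in Lemma \ref{L6} sum to at most $\frac12$. Let $\mathcal G$ be the set of odd squarefree $d\le B$ having no divisor $u>u_0$ with $\ord(u)<u^{1/10}$. This set is closed under taking divisors, and
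$$
h=\sum_{d\in\mathcal G}\frac1{\phi(d)}\ge\frac12\sum_{d\le B\text{ odd}}\frac{\mu^2(d)}{\phi(d)}\gtrsim n .
$$
Let $c_d$ denote the Ramanujan sum. We use Selberg's majorant in the form (cf.\ \cite{G-T})
$$
\nu(y)=\frac1h\Big(\sum_{d\in\mathcal G}\frac{\mu(d)}{\phi(d)}c_d(y)\Big)^2 .
$$
It equals $h$ at every power of a prime $p>B$. There are at most $Bn$ powers of primes $p\le B$ in $\Omega$. Hence
\be\label{maj}
V(x)\lesssim\mathbf E\,\nu(x+X)+V_0(x),\qquad V_0\ge0,\quad\|V_0\|_2\lesssim N^{-1/3}.
\ee

Let $\mathcal R$ be the set of divisors of the numbers $\operatorname{lcm}(d,d')$ with $d,d'\in\mathcal G$. Each $r\in\mathcal R$ is at most $B^2$ and is a product of two elements of $\mathcal G$. Therefore
\be\label{order}
\ord(r)\gtrsim r^{1/20}\qquad(r\in\mathcal R).
\ee
We have $\nu=\sum_{r\in\mathcal R}\lambda_rc_r$ with
\be\label{coef}
|\lambda_r|\le3^{\omega(r)}/\phi(r)\le5^{\omega(r)}/r .
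\ee
To see this, write $d=gu$ and $d'=gv$ with $g=(d,d')$. The identity $c_p^2=(p-1)+(p-2)c_p$ gives
$$
c_dc_{d'}=\sum_{g=g_1g_2}\phi(g_1)\prod_{p\mid g_2}(p-2)\ c_{uvg_2}.
$$
Each factorization $r=uvg_2$ thus contributes at most $\frac1{h\phi(r)}\sum_{g_1\in\mathcal G}\frac1{\phi(g_1)}=\frac1{\phi(r)}$ to $|\lambda_r|$.

Put $\Gamma(\theta)=\frac1m\sum_{j=1}^m\cos(2\pi2^j\theta)$. Then
\be\label{expand}
\mathbf E\,\nu(x+X)=\sum_{r\in\mathcal R}\ \sum_{\theta=a/r\text{ reduced}}\lambda_r\Gamma(\theta)^ke(\theta x).
\ee

\emph{Moduli of small order.} Suppose $\ord(r)\le n^{3/4}$. By \eqref{order}, $r\lesssim n^{15}$. Split the sum defining $\Gamma$ into complete periods and a remainder, and apply \eqref{sub} with $\beta=1/21$. We get
$$
|\Gamma(\theta)|\lesssim r^{-\ve_0}+n^{-1/4}\lesssim r^{-\ve_1},\qquad\ve_1=\min(\ve_0,1/60).
$$
Fix $k=\lceil3/\ve_1\rceil\ge180$. These $r$ contribute $O(\sum_r5^{\omega(r)}r^{-3})=O(1)$ to \eqref{expand}, uniformly in $x$.

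Let $G=\sum g_\theta e_\theta$ be the part of \eqref{expand} with $\ord(r)>n^{3/4}$. It is real, and $|G|\le1+G^2$. For a suitable $C_1$, \eqref{maj} now gives $H\lesssim G^2+V_0$. By Lemma \ref{L2}, $\E[V_0P]\lesssim N^{-1/4}\E[P]$. So it remains to prove
\be\label{goal}
\E[G^2P]\lesssim n^{-2/3}\,\E[P].
\ee

\emph{Moduli of large order.} We first show that
\be\label{var}
\sum_\theta|g_\theta|^2\lesssim n^{-7/10}.
\ee
Let $Z$ be the sum of two independent copies of $X$. Then $\sum_{a\bmod r}\Gamma(a/r)^{2k}=r\,\mathbf P(r\mid Z)$, so \eqref{coef} gives
\be\label{var2}
\sum_\theta|g_\theta|^2\le\mathbf E\sum_{\substack{r\in\mathcal R,\ r\mid Z\\ \ord(r)>n^{3/4}}}\frac{25^{\omega(r)}}r .
\ee

Suppose that one of the $2k$ exponents occurring in $Z$, say $j$, is at distance more than $\log_2(4k)$ from all the others. Then $Z\not\equiv0\pmod{2^{j+1}}$. So if $Z=0$, the exponents form at most $k$ clusters of bounded diameter. Hence $\mathbf P(Z=0)\lesssim n^{-k}$, and this event contributes $O(n^{25-k})$ to \eqref{var2}.

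A nonzero $Z$ has $O(n)$ prime factors, and therefore
\be\label{div}
\sum_{r\mid Z}\mu^2(r)25^{\omega(r)}/r\lesssim(\log n)^{25}.
\ee
Also, conditioning on all but one summand of $Z$ gives
\be\label{one}
\mathbf P(r\mid Z)\le1/\ord(r)+1/m .
\ee
We split the contribution of $Z\ne0$ to \eqref{var2} into three parts.
\begin{itemize}
\item By \eqref{one}, the $r\le n^{20}$ contribute $O(n^{-3/4}(\log n)^{25})$.
\item By \eqref{div}, the $r$ with a prime factor exceeding $n^2$ contribute $O(n^{-1}(\log n)^{25})$.
\item Every other $r$ has a divisor $u\in(n^{20},n^{22}]$, and $\ord(u)\gtrsim n$ by \eqref{order}. Using \eqref{div} for $r/u$ and \eqref{one} for $u$, these $r$ contribute $O(n^{-1}(\log n)^{50})$.
\end{itemize}
This proves \eqref{var}.

Now write $G^2=\sum_{\xi\in\mathcal F(B^4)}b_\xi e_\xi$. By \eqref{coef}, $\sum|b_\xi|\le(\sum|g_\theta|)^2\lesssim B^5$. Lemmas \ref{L1}(iii) and \ref{L2} show that the non-resonant $\xi$ contribute $O(B^{-1}\|P\|_2)=O(B^{-1/2}\E[P])$ to \eqref{goal}.

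If $\xi$ has denominator $s$, then
\be\label{bxi}
|b_\xi|\lesssim\min\big(n^{-7/10},\ n^{25}s^{-1/2}\big).
\ee
The first bound follows from \eqref{var} and Cauchy--Schwarz. For the second, decompose $\theta=\sum_{2<p\le B}\theta_p$ with $\theta_p\in\frac1p\mathbb Z/\mathbb Z$. By \eqref{coef}, $|g_\theta|\le\prod_p\gamma_p(\theta_p)$, where $\gamma_p(0)=1$ and $\gamma_p=5/p$ elsewhere. The convolution $\gamma_p*\gamma_p$ is at most $1+25/p$ at $0$ and at most $35/p$ elsewhere. So $|b_\xi|\lesssim n^{25}35^{\omega(s)}/s$.

Use the first bound in \eqref{bxi} for $s\le n^{60}$, and the second on dyadic ranges $s>n^{60}$. Lemma \ref{L1}(i) gives
$$
\sum_{\xi\text{ resonant}}|b_\xi|\lesssim n^{60\ve-7/10}+n^{60\ve-5}\lesssim n^{-2/3}.
$$
Since $|\E[e_\xi P]|\le\E[P]$, \eqref{goal} follows.
\end{proof}

We now pass from polynomials to monotone functions. The power saving in Proposition \ref{P3} allows us to enlarge the set $[f=1]$ by a small power of $n$.

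\begin{lemma}\label{L7}
If $f$ is monotone and Boolean with $\kappa\le\delta/48$, then $\E[Hf]\lesssim n^{-1/2}\alpha$.
\end{lemma}

\begin{proof}
Let $d=\lfloor\delta n/3\rfloor$, $t=(\log n)/d$ and $F=R_t^+f$. Then $F\ge f$. Write $F=F_1+F_2$, where $F_1$ is the part of degree $\le d$.

The functions $\prod_{j\in S}(\sigma_j-t)/\sqrt{1-t^2}$ form an orthonormal basis for $\E_t$, and $R_t^+$ maps them to $(\frac{1-t}{1+t})^{|S|/2}w_S$. Hence
$$
\|F_1\|_2^2\le\E_t[f],\qquad\|F_2\|_2^2\le e^{-2td}\,\E_t[f]=n^{-2}\,\E_t[f].
$$
Since $f\le F^2\le2F_1^2+2F_2^2$ and $H\le n$, Proposition \ref{P3} gives $\E[Hf]\lesssim n^{-2/3}\E_t[f]$. Finally $tm\le4\delta^{-1}\log n$, so \eqref{bias} gives $\E_t[f]\lesssim n^{8\kappa/\delta}\alpha\le n^{1/6}\alpha$.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
All constants chosen so far are absolute. By taking $c$ small, we may assume that $\kappa$ is smaller than any prescribed absolute constant.

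Apply Proposition \ref{P1} with $\delta/3$ in place of $\delta$. Since $V\le C_1+H$, Proposition \ref{P3} and Lemma \ref{L7} give
\be\label{Vf}
\E\big[V|f-\Phi^2|\big]\le C_1\|f-\Phi^2\|_1+\E[Hf]+\E[H\Phi^2]\lesssim\kappa\alpha .
\ee

Define
$$
U_\pm g(x)=\frac2m\sum_{j:\ \sigma_j(x)=\mp1}g(\tau_jx).
$$
These operators are adjoint to each other, are bounded on $L^1$ and $L^\infty$, and raise degrees by at most $1$. Up to normalization, $U_+\Lambda$ is the function $\tilde\Lambda$ of \cite{B1}. Put
$$
v_\pm=U_\pm^k1=\prod_{0\le i<k}\Big(1\mp\frac Ym-\frac{2i}m\Big),\qquad K_\pm g=(2-v_\pm)\,U_\pm^kg .
$$
Then $0\le v_\pm\le2^k$ and $|v_\pm-1|\lesssim(1+|Y|)/m$. The factor $2-v_\pm$ is a polynomial substitute for $1/v_\pm$.

The operators $K_\pm$ are bounded on $L^1$ and $L^\infty$, and raise degrees by at most $2k$. Since $\tau_jx=x\pm2^j$, their adjoints satisfy
\be\label{adj}
|K_\pm^*\Lambda|\lesssim U_\mp^k\Lambda\le4^kV .
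\ee
By \eqref{inf},
$$
\|U_\pm f-f\|_1\le\frac2m\sum_j\|f-\tau_jf\|_1+\frac1m\E[f|Y|]\lesssim\kappa\alpha .
$$
Hence $\|U_\pm^kf-f\|_1\lesssim\kappa\alpha$. From $K_\pm f-f=(2-v_\pm)(U_\pm^kf-f)+(1-v_\pm)f$ and \eqref{inf}, we get
\be\label{Kf}
\|K_\pm f-f\|_1\lesssim\kappa\alpha .
\ee

The polynomial $K_\pm\Phi^2$ has degree at most $\delta n$ and $L^1$ norm $O(\alpha)$. Therefore
\be\label{chain}
\begin{aligned}
\E[\Lambda K_\pm f]&=\E[\Lambda K_\pm\Phi^2]+O(\kappa\alpha)&&\text{by \eqref{Vf} and \eqref{adj}}\\
&=\E[\Lambda^\sharp K_\pm\Phi^2]+O(\kappa\alpha)&&\text{by Proposition \ref{P2}}\\
&=\E[\Lambda^\sharp f]+O(\kappa\alpha)&&\text{by Proposition \ref{P1}, \eqref{Kf} and }\|\Lambda^\sharp\|_\infty\lesssim1\\
&=2\alpha+O(\kappa\alpha)&&\text{by Lemma \ref{L5}.}
\end{aligned}
\ee

It remains to compare $K_\pm f$ with $f$ pointwise. By monotonicity, $U_+^kf\ge v_+f$ and $U_-^kf\le v_-f$. On the set $\Omega_0=[\,|Y|\le m\sqrt\kappa\,]$ we have $(1-v_\pm)^2\le C\kappa\le\frac12$, and in particular $2-v_\pm>0$. Since $(2-v)v=1-(1-v)^2$, it follows that
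$$
K_+f\ge(1-C\kappa)f,\qquad K_-f\le f\qquad\text{on }\Omega_0 .
$$
The complement of $\Omega_0$ has measure at most $2e^{-m\kappa/2}$. This is at most $\alpha e^{-\sqrt m/4}$, because $m\kappa\ge4L$ and $m\kappa\ge\sqrt m$. As $\Lambda\le n$, the complement contributes $O(\kappa\alpha)$. Thus
$$
(1-C\kappa)\,\E[\Lambda f]\le\E[\Lambda K_+f]+O(\kappa\alpha),\qquad\E[\Lambda K_-f]\le\E[\Lambda f]+O(\kappa\alpha).
$$
With \eqref{chain} this gives $\E[\Lambda f]=2\alpha+O(\kappa\alpha)$. Since $|\Omega|=N/2$, this is \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $|x|=\sum_{j=1}^mx_j$. Let $b_l$ and $\alpha_l$ be the measures of $[\,|x|=l\,]$ and $[\,|x|\ge l\,]$. Take $l$ maximal with $\alpha_{l+1}\ge\alpha$. For small $c$ we have $m/2-2\le l\le2m/3$. In this range, with $z=\sqrt m+|l-m/2|$, the standard binomial estimates read
$$
\alpha_l\asymp\alpha_{l+2},\qquad b_l\asymp\alpha_l\,z/m,\qquad\log(e/\alpha_l)\asymp z^2/m .
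$$
Hence $\alpha_l\asymp\alpha$ and $b_l\asymp\kappa\alpha$.

Let $f_\pm$ be the indicator function of
$$
[\,|x|>l\,]\ \cup\ [\,|x|=l,\ \pm(\Lambda(x)-2)>0\,].
$$
Both functions are monotone, with means between $\alpha_{l+1}$ and $\alpha_l$. Since $\Lambda(x)$ is $0$ or the logarithm of a prime, $|\Lambda(x)-2|\ge1/20$ for every $x$. Therefore
$$
\E[(\Lambda-2)f_+]-\E[(\Lambda-2)f_-]\ge b_l/20\gtrsim\kappa\alpha,
$$
and one of $f_+$, $f_-$ has the required property.
\end{proof}

\begin{proof}[Proof of the Corollary]
Every monotone Boolean $f$ satisfies
\be\label{add}
\sum_{x\in\Omega}\Lambda(x)f(x)=N\,\E[f]+O(N/\sqrt n).
\ee
This follows from Theorem \ref{T1} if $\E[f]\ge2^{-cn}$, and from $\Lambda\le n$ otherwise.

An antichain $\mathcal A$ is the difference of two nested monotone sets, and $|\mathcal A|\lesssim N/\sqrt n$ by Sperner's theorem. So \eqref{add} gives $\sum_{x\in\mathcal A}\Lambda(x)\lesssim N/\sqrt n$. Hence $\mathcal A$ contains $O(Nn^{-3/2})$ primes.

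Conversely, \eqref{add} shows that the levels $|x|=l$ with $|l-m/2|\le\sqrt m$ together carry $\Lambda$-mass $\gtrsim N$. Higher prime powers are negligible, so one of these levels contains $\gtrsim Nn^{-3/2}$ primes.
\end{proof}

\begin{thebibliography}{xxxxxx}

\bibitem[B1]{B1} J.~Bourgain, \emph{Monotone Boolean functions capture their primes}, arXiv:1211.6760.

\bibitem[B2]{B2} J.~Bourgain, \emph{A prime number theorem for the majority function}, arXiv:1211.3430.

\bibitem[B3]{B3} J.~Bourgain, \emph{On the Fourier-Walsh spectrum of the Moebius function}, arXiv:1112.1423.

\bibitem[B4]{B4} J.~Bourgain, \emph{Prescribing the binary digits of primes, II}, Israel J. Math. 206 (2015), 165--182; arXiv:1307.0398.

\bibitem[B5]{B5} J.~Bourgain, \emph{Exponential sum estimates over subgroups of $\mathbb Z_q^*$, $q$ arbitrary}, J. Anal. Math. 97 (2005), 317--355.

\bibitem[B-T]{B-T} N.~Bshouty, C.~Tamon, \emph{On the Fourier spectrum of monotone functions}, J. ACM 43 (1996), 747--770.

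\bibitem[D-M-R]{D-M-R} M.~Drmota, C.~Mauduit, J.~Rivat, \emph{Primes with an average sum of digits}, Compos. Math. 145 (2009), 271--292.

\bibitem[F-K-V]{F-K-V} V.~Feldman, P.~Kothari, J.~Vondr\'ak, \emph{Tight bounds on $\ell_1$ approximation and learning of self-bounding functions}, Proc. ALT 2017.

\bibitem[Ga1]{Ga1} P.~X.~Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970), 329--339.

\bibitem[Ga2]{Ga2} P.~X.~Gallagher, \emph{Primes and powers of 2}, Invent. Math. 29 (1975), 125--142.

\bibitem[G-T]{G-T} B.~Green, T.~Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux 18 (2006), 147--182.

\bibitem[Iw]{Iw} H.~Iwaniec, \emph{On zeros of Dirichlet's $L$ series}, Invent. Math. 23 (1974), 97--104.

\bibitem[I-K]{I-K} H.~Iwaniec, E.~Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53, 2004.

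\bibitem[K-R]{K-R} P.~Kurlberg, Z.~Rudnick, \emph{On quantum ergodicity for linear maps of the torus}, Comm. Math. Phys. 222 (2001), 201--227.

\bibitem[Ro]{Ro} N.~P.~Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. 109 (1934), 668--678.

\end{thebibliography}
\end{document}
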